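\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathrsfs,enumitem}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\E}{\mathbb E}
\newcommand{\Prb}{\mathbb P}
\newcommand{\Q}{\mathbb Q}
\newcommand{\one}{\mathbf 1}
\newcommand{\cD}{\mathcal D}
\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}
\newcommand{\cL}{\mathcal L}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\Cov}{Cov}
\DeclareMathOperator{\Diag}{Diag}
\DeclareMathOperator{\dist}{dist}
\setlist{itemsep=3pt,topsep=5pt}

\title{The AKLT Model Is Gapped on the Diamond Lattice\\
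and on Every Bipartite Lattice of Degree at Most Four}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that the spin-2 AKLT antiferromagnet on the three-dimensional
diamond lattice has a unique zero-energy state and a spectral gap.
The proof applies to every bipartite graph with maximum degree at most
four and polynomial volume growth. It therefore establishes the
conjecture of Affleck, Kennedy, Lieb, and Tasaki on lattices of degree
at most four for all bipartite lattices, in every dimension.
With constants depending only on the growth bound, we obtain the
following.
\begin{enumerate}[label=(\roman*),leftmargin=*]
\item \textbf{A uniform gap.}
On every finite graph in the class, the first excited energy is at
least a positive constant.
\item \textbf{Local indistinguishability.}
States with zero energy in a region agree on observables inside it,
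up to an error exponentially small in the distance to its boundary.
\item \textbf{A unique gapped state in infinite volume.}
On every infinite graph in the class, the zero-energy state is unique
and gapped, and all its truncated correlations decay exponentially.
\end{enumerate}
At degree four, the loop expansion of the AKLT state lies exactly at
its tree threshold. We control this loop gas with the first-hit
exploration that Miao introduced to sample the critical Ising model.
We then recover classical spins from the loops, remove the influence
of arbitrary boundary conditions, and turn a Poincar\'e inequality for
the loops into a gap for the Hamiltonian. No numerical computation is used.
\end{abstract}

\clearpage
{\small\tableofcontents}
\clearpage

\section{Introduction}\label{sec:intro}

The models of Affleck, Kennedy, Lieb, and Tasaki (AKLT) are
rotation-invariant quantum antiferromagnets whose ground states can be
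written down exactly \cite{AKLT87,AKLT88}. The spin-one AKLT chain has a
unique ground state, exponentially decaying correlations, and a spectral
gap, and it is the standard rigorous example of the Haldane phase.
In higher dimensions the ground state is just as explicit, but these
three properties are much harder to decide.

Let $G=(V,E)$ be a simple graph, and place a quantum spin of size
$\deg(x)/2$ at each vertex $x$. For an edge $e=xy$, let $P_e$ be the
orthogonal projection onto the largest total spin of its endpoints,
namely $(\deg(x)+\deg(y))/2$. The AKLT Hamiltonian is
\[
 H=\sum_{e\in E}P_e .
\]
On a finite graph its kernel is spanned by a single unit vector $\Psi$,
the valence-bond state. For $\Lambda\subseteq V$, we write $H_\Lambda$
for the sum of $P_e$ over edges with at least one endpoint in $\Lambda$.

On a tree, spin correlations decrease by a factor of three with each
edge. Degree four is therefore critical, and regular trees of degree at
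least five have N\'eel order \cite{AKLT88,FNW92}.
AKLT conjectured that on regular lattices of degree at most four the
model has a unique ground state in the thermodynamic limit and a
spectral gap \cite{AKLT88}; we follow the formulation recorded in
\cite{JNY26}. The gap is known on the hexagonal lattice, which has
degree three \cite{LSW20,PW20}.

The basic three-dimensional case is the spin-2 model on the diamond
lattice. Monte Carlo simulations indicate that its ground state is
disordered, whereas the spin-3 state on the cubic lattice appears to be
ordered \cite{PSA09}. Guo, Pomata, and Wei proved a gap after an extra
spin is inserted on every diamond edge, and left the undecorated lattice
open \cite{GPW21}. This is the question we address:
\begin{quote}
\emph{Does the AKLT model have a unique gapped ground state on the
diamond lattice, and on degree-four lattices of arbitrary dimension?}
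\end{quote}
We prove that it does whenever the lattice is bipartite.
The argument needs neither periodicity nor planarity.

\subsection{Gap and uniqueness guarantees}\label{sec:guarantees}

Let $B_r(x)$ be the set of vertices at graph distance at most $r$ from $x$.

\begin{definition}[Admissible graphs]\label{def:admissible}
Fix $D,d\ge1$. A finite or infinite graph is \emph{admissible} if it is
connected, simple, and bipartite, has at least one edge, has maximum
degree at most four, and satisfies
\[
 |B_r(x)|\le Dr^d\qquad(x\in V,\ r\ge1).
\]
\end{definition}

Every periodic lattice has polynomial growth. The diamond lattice has
vertex set $\mathbb Z^3\times\{0,1\}$, with $(n,0)$ adjacent to $(n,1)$
and to $(n+e_i,1)$ for $i=1,2,3$. It is admissible with $D=54$ and $d=3$.
So is each \emph{diamond torus}, obtained by reducing the coordinates of
$n$ modulo integers $L_1,L_2,L_3\ge2$.
Throughout, $C$ and $c$ denote positive constants that depend only on
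$D,d$ and may change from line to line.

\paragraph{The gap in finite volume.}
The first result is uniform over the whole class.

\begin{theorem}[Uniform spectral gap]\label{thm:gap}
There is $g_*=g_*(D,d)>0$ such that, on every finite admissible graph,
\[
 \langle\psi,H\psi\rangle\ge g_*\|\psi\|^2
 \qquad\text{for all }\psi\perp\Psi .
\]
In particular, the spin-2 AKLT model on diamond tori has a gap bounded
below independently of the side lengths.
\end{theorem}

\paragraph{Independence of the boundary.}
The second result is the property known as local topological quantum
order. Let $\Pi_\Lambda$ be the orthogonal projection onto $\ker H_\Lambda$.

\begin{theorem}[Local indistinguishability]\label{thm:ltqo}
On a finite admissible graph, let $\Delta\subseteq\Lambda\subseteq V$.
Every observable $O$ supported on $\Delta$ satisfies
\[
 \bigl\|\Pi_\Lambda O\Pi_\Lambda-\langle\Psi,O\Psi\rangle\Pi_\Lambda\bigr\|
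 \le C|\Delta|\,e^{-c\dist(\Delta,V\setminus\Lambda)}\|O\| .
\]
\end{theorem}

\paragraph{The thermodynamic limit.}
On an infinite graph, a state $\varrho$ on the algebra of local
observables has \emph{zero energy}, or is frustration-free, if
$\varrho(P_e)=0$ for every edge. Uniqueness of the ground state refers
to these states.

\begin{corollary}[A unique gapped state]\label{cor:infinite}
On every infinite admissible graph, and in particular on the diamond
lattice, there is exactly one zero-energy state $\varrho$.
Observables $O,O'$ supported on finite sets $\Delta,\Delta'$ satisfy
\begin{align}
 |\varrho(OO')-\varrho(O)\varrho(O')|
 &\le C|\Delta|\,e^{-c\dist(\Delta,\Delta')}\|O\|\,\|O'\|,
 \label{eq:clustering}\\
 \varrho\bigl(O^*[H,O]\bigr)
 &\ge g_*\bigl(\varrho(O^*O)-|\varrho(O)|^2\bigr).
 \label{eq:gns}
\end{align}
Thus the GNS Hamiltonian of $\varrho$ has a simple ground state and no
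spectrum in $(0,g_*)$.
\end{corollary}

\subsection{Proof strategy}\label{sec:strategy}

We deduce the quantum statements from a theorem about a classical
model with twelve states per vertex. Call the two vertex classes even
and odd, and let $p,q>0$ satisfy
\[
 p^2=\frac{5-\sqrt5}{10},\qquad q^2=\frac{5+\sqrt5}{10}.
\]

\begin{definition}[The classical model]\label{def:classical}
At an even vertex, the spin $S_x\in\mathbb R^3$ is a cyclic shift of one
of the vectors $(0,\pm p,\pm q)$. At an odd vertex it is a cyclic shift
of one of $(0,\pm q,\pm p)$. These are the vertex sets of two
icosahedra. On a finite graph the spin law is
\[
 \mu(S)\propto\prod_{xy\in E}(1+S_x\cdot S_y).
\]
\end{definition}

\begin{theorem}[Mixing of the classical model]\label{thm:classical}
There is $R=R(D,d)$ such that the following hold on every finite
admissible graph.
\begin{enumerate}[label=(\roman*)]
\item For $\Delta\subseteq\Lambda\subseteq V$, conditioning on any values
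of $S_{V\setminus\Lambda}$ changes the law of $S_\Delta$ by at most
$C|\Delta|e^{-c\dist(\Delta,V\setminus\Lambda)}$ in total variation.
\item For every function $f$ of the spins,
\[
 \Var_\mu f\le C\sum_{x\in V}
 \E_\mu\bigl|f-\E_\mu[f\mid S_{V\setminus B_R(x)}]\bigr|^2 .
\]
\end{enumerate}
\end{theorem}

Evaluating a quantum state $\psi$ on icosahedral coherent states
preserves its norm, and $|\Psi|^2$ becomes $\mu$.
Part (ii), applied to $f=\psi/\Psi$, gives Theorem~\ref{thm:gap}.
Part (i) gives Theorem~\ref{thm:ltqo}.
The proof of Theorem~\ref{thm:classical} has three steps.

\paragraph{First-hit exploration at the tree threshold.}
Expanding the product in $\mu$ gives a repulsive gas of closed trails
with weight $1/3$ per step. A nonbacktracking walk has up to three
choices per step, so the gas is critical in the same sense as the
even-subgraph model studied by Miao \cite{Miao26}. His observation is
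that a walk which first hits a polymer can go on to complete it, and
that different completions exclude one another. This bounds the weighted
conflict operator without any counting of polymers.
We design an exploration for the AKLT loops that gives the bound $5/2$.
Since $5/2<e$, the loop gas has decay of influence and a Poincar\'e
inequality, under every conditioning of the loops.

\paragraph{Removing the boundary condition.}
The spins can be recovered from the loops by adding independent edges
and giving each resulting cluster a random sign. An arbitrary spin
boundary condition introduces negative terms in the loop expansion,
and comparing it with a positive one costs a factor exponential in the
surface area. We show that on an inner sphere the cost is exponential
only in the number of vertices that clusters join to the boundary.
Together with a multi-point bound, this halves the expected number of
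such vertices across each shell of polylogarithmic thickness.
Clusters are consequently small under every boundary condition.

\paragraph{From loop moves to local moves.}
In two dimensions, part (i) would imply strong spatial mixing
\cite{MOS94} and hence part (ii). In higher dimensions influence can
travel along a boundary, and strong mixing may fail \cite{Shl86}.
We instead compare two Dirichlet forms. The loop form controls
resampling a ball of spins at a cost polynomial in its radius.
Conversely, it is controlled by resampling balls of one fixed radius,
plus larger balls with exponentially small weights. The contribution of
the larger balls can then be absorbed.

\subsection{Related work}\label{sec:related}

\paragraph{Spectral gaps of AKLT models.}
Lemm, Sandvik, and Wang \cite{LSW20} and Pomata and Wei \cite{PW20}
established the hexagonal gap by combining finite-size criteria with
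large numerical computations. Kastoryano \cite{Kas26} treats that
lattice through factorization of boundary states.
Gaps are also known when edges are subdivided into sufficiently long
chains \cite{ALLNY20,LY23}. Guo, Pomata, and Wei \cite{GPW21} handle
the singly decorated diamond lattice and two planar lattices of degree
four, again with numerical input. Theorem~\ref{thm:gap} requires no
decoration and holds in every dimension. Unlike those works, we do not
give a numerical value for the gap.

\paragraph{Uniqueness and decay of correlations.}
The coherent-state representation and the classical weight
$1+S_x\cdot S_y$ are due to Arovas, Auerbach, and Haldane \cite{AAH88}.
Kennedy, Lieb, and Tasaki \cite{KLT88} developed the loop expansion.
They proved uniqueness and exponential clustering on the hexagonal
lattice, and decay of the two-point function on square tori.
Jackson, Nachtergaele, and Young \cite{JNY26} prove local topological
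quantum order on the hexagonal lattice and on decorated square lattices.
The present proof does not need a convergent cluster expansion.

\paragraph{Polymer methods and other tools.}
From \cite{Miao26} we take the first-hit argument (Section~3.3 there),
its use together with the spectral threshold $e$ (Section~3.2), and the
recovery of spins from coloured loops (Section~5.5).
The sampling theorem of that paper gives almost-linear mixing under an
upper spectral bound. We need a constant gap and soft interactions, so we
prove the polymer estimates directly.
The recursion and square-root potential in Lemma~\ref{lem:influence}
follow Michelen and Perkins \cite{MP23,MP21}, who built on Weitz \cite{Wei06}.
The proof of Proposition~\ref{prop:loop-poincare} combines spectral
independence \cite{ALO20} with the localization behind field dynamics
\cite{CFYZ21,CE22}.

The cluster representation adapts those of Edwards and Sokal \cite{ES88},
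Wolff \cite{Wol89}, and Grimmett and Janson \cite{GJ09}.
Lemma~\ref{lem:multipoint} is a random-walk bound in the style of
\cite{BFS82}. Paying a finite-energy cost for a small number of crossing
objects is a familiar step in the study of Gibbs states; see, for
example, \cite{CDIV14}. The correspondence between reversible dynamics
and frustration-free Hamiltonians appears in \cite{Hen04,VWPC06}.

\paragraph{Organization.}
Section~\ref{sec:prelim} counts trails and recalls the polynomial
representation. Section~\ref{sec:loops} analyzes the loop gas, and
Section~\ref{sec:clusters} recovers the spins and bounds their clusters.
Section~\ref{sec:spins} proves Theorem~\ref{thm:classical}.
Section~\ref{sec:quantum} proves the quantum results, and
Section~\ref{sec:discussion} lists open problems.

\section{Preliminaries}\label{sec:prelim}

Until the proof of Corollary~\ref{cor:infinite}, $G$ is a finite
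admissible graph. We write $\partial A$ for the set of vertices outside
$A$ with a neighbour in $A$, and put $\dist(\cdot,\varnothing)=\infty$.

\subsection{Trails}

A \emph{trail} is a walk that uses no edge twice. Polynomial growth makes
trails with weight $1/3$ per step strictly subcritical.

\begin{lemma}[Trail bound]\label{lem:trails}
There is $c_0=c_0(D,d)>0$ such that, for every vertex $v$,
\[
 \sum_{\text{trails }\pi\text{ from }v}3^{-|\pi|}e^{c_0|\pi|}\le C .
\]
\end{lemma}

\begin{proof}
Choose $n_0$ with $3^{n_0}>Dn_0^d$, and put $n_1=2n_0+1$.
We claim that each directed edge $a$ has at most $3^{n_1}-1$ extensions
by $n_1$ steps to a trail. Otherwise it has the maximal number
$3^{n_1}$ of nonbacktracking extensions, and every nonbacktracking
extension by at most $n_1$ steps is a trail. Two of the $3^{n_0}$
extensions by $n_0$ steps end at the same vertex. Removing their longest
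common terminal segment leaves nonempty walks $\pi,\pi'$ with the same
endpoint and different last edges. Follow $a$ and $\pi$, and then the
reversals of $\pi'$ and $a$. This is a nonbacktracking extension by at
most $n_1$ steps that repeats an edge, a contradiction.

There are therefore at most $4\cdot3^j(3^{n_1}-1)^k$ trails of length
$1+kn_1+j$ from $v$. The lemma follows by summing.
\end{proof}

\subsection{Icosahedral spins}

We have $p^2+q^2=1$ and $p^2q^2=1/5$. If $S$ is uniform on either
icosahedron, its moments of odd total degree vanish, and
\begin{equation}\label{eq:moments}
 \E S^aS^b=\frac{\delta_{ab}}3,\qquad
 \E S^aS^bS^{a'}S^{b'}=
 \frac{\delta_{ab}\delta_{a'b'}+\delta_{aa'}\delta_{bb'}
       +\delta_{ab'}\delta_{a'b}}{15}.
\end{equation}
These are also the moments of the uniform law on the sphere.
Thus a moment of degree $2n\le4$ is a sum over colour-preserving
pairings, each with weight $\mathsf m_n$, where
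\begin{equation}\label{eq:m}
 \mathsf m_0=1,\qquad \mathsf m_1=\tfrac13,\qquad \mathsf m_2=\tfrac1{15}.
\end{equation}
We use different icosahedra on the two vertex classes to keep all edge
factors positive. For adjacent vertices,
$\sum_a|S_x^aS_y^a|\le2pq<0.9$, and so
\begin{equation}\label{eq:finite-energy}
 \tfrac1{10}\le1+S_x\cdot S_y\le2 .
\end{equation}

\subsection{The polynomial representation}\label{sec:polynomial}

We recall the description in \cite{AAH88,KLT88}. The Hilbert space at
$x$ consists of the homogeneous polynomials of degree $\deg(x)$ in
$z_x\in\mathbb C^2$, with the $L^2$ inner product of the uniform law on
unit vectors. Restriction to $z_x=z_y$ is an equivariant map onto the
top-spin representation. Hence $P_{xy}\psi=0$ exactly when $\psi$ is
divisible by $[z_x,z_y]=\det(z_x,z_y)$.
These brackets are pairwise nonproportional irreducible polynomials.
Counting degrees gives
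\begin{equation}\label{eq:kernel}
 \ker H_\Lambda=\bigl\{\Psi_\Lambda\phi:\ \phi\text{ does not involve }
 (z_x)_{x\in\Lambda}\bigr\},\qquad
 \Psi_\Lambda=\prod_{xy\text{ meets }\Lambda}[z_x,z_y],
\end{equation}
where $\phi$ ranges over polynomials of the appropriate degrees.
In particular, $\Psi$ is a multiple of $\Psi_V$.

For each possible value of $S_x$, fix a unit vector $z_x$ whose Bloch
vector is $S_x$ if $x$ is even and $-S_x$ if $x$ is odd.
Write $\psi(S)$ for the value of $\psi$ at these vectors.
In each variable, $\overline\phi\,\psi$ is a polynomial of degree at most
four in the Bloch vector. By \eqref{eq:moments},
\begin{equation}\label{eq:isometry}
 \langle\phi,\psi\rangle=\E_0\bigl[\overline{\phi(S)}\,\psi(S)\bigr],
\end{equation}
where $\E_0$ averages over independent uniform icosahedral spins.
The same formula holds on any subset of the vertices.
Finally, $|[z_x,z_y]|^2=(1+S_x\cdot S_y)/2$. Thus $\Psi(S)$ never
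vanishes, and $|\Psi(S)|^2$ is the density of $\mu$ with respect to the
uniform law.

\section{The Loop Gas and Its Exploration}\label{sec:loops}

We define the loop gas and state its two mixing properties.
Both follow from the first-hit bound in Section~\ref{sec:first-hit}.

\subsection{The polymer model}

\begin{definition}[Loop gas]\label{def:loops}
A \emph{loop} $\gamma$ is a nonempty closed trail, taken up to cyclic
shift and reversal, together with a colour in $\{1,2,3\}$.
Let $|\gamma|$ be its length and $t(\gamma)$ the number of vertices it
visits twice. Two loops \emph{meet} if they share a vertex. Put
\[
 w_\gamma=3^{-|\gamma|}(3/5)^{t(\gamma)},\qquad
 J(\gamma,\gamma')=
 \begin{cases}
 0,&\gamma,\gamma'\text{ share an edge},\\
 (3/5)^{\#\{\text{shared vertices}\}},&\text{otherwise}.
 \end{cases}
\]
For activities $0\le\lambda\le w$, the loop gas is the law on sets $X$
of loops given by
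\[
 \nu_\lambda(X)=\frac1{Z(\lambda)}\prod_{\gamma\in X}\lambda_\gamma
 \prod_{\{\gamma,\gamma'\}\subseteq X,\ \gamma\ne\gamma'}J(\gamma,\gamma').
\]
\end{definition}

Under $\nu_w$, an edge-disjoint family that visits each vertex $v$
exactly $n_v$ times has weight $\prod_v\mathsf m_{n_v}$.
Write $J_\gamma=J(\gamma,\cdot)$, and multiply vectors coordinatewise.
If we reveal which loops of a prescribed collection are present, the
remaining loops again form a loop gas. Their activities are multiplied
by $J_\gamma$ for each revealed present loop $\gamma$, and are zero on
the prescribed collection. Lemma~\ref{lem:trails} gives
\begin{equation}\label{eq:tail}
 \sum_{\gamma\ni v}w_\gamma e^{c_0|\gamma|}\le C\qquad(v\in V).
\end{equation}

\begin{proposition}[Spatial mixing of loops]\label{prop:loop-mixing}
Let $A,W\subseteq V$, and suppose that $0\le\lambda\le w$, with
$\lambda_\gamma=w_\gamma$ for all loops avoiding $W$.
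The laws of the set of loops meeting $A$ under $\nu_\lambda$ and $\nu_w$
are within total variation distance $C\sum_{v\in A}e^{-c\dist(v,W)}$.
\end{proposition}

\begin{proposition}[Poincar\'e inequality for loops]\label{prop:loop-poincare}
For all $0\le\lambda\le w$ and all real functions $f$,
\[
 \Var_{\nu_\lambda}f\le C\,\E_{\nu_\lambda}\sum_{\gamma\in X}
 \bigl(f(X)-f(X\setminus\{\gamma\})\bigr)^2 .
\]
\end{proposition}

\subsection{Exploration and first-hit bound}\label{sec:first-hit}

The exploration from a vertex $s$ is the random trail with the following
rules.
\begin{enumerate}[label=(\roman*)]
\item Leave $s$ along each incident edge with probability $1/4$.
\item On arriving at a new vertex, take each of its other edges with
probability $1/3$.
\item On arriving at a previously visited vertex, with probability $1/5$
take a uniformly chosen unused incident edge, if there is one.
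\end{enumerate}
At each step the exploration stops with the remaining probability.

\begin{lemma}[First-hit bound]\label{lem:first-hit}
There are numbers $h_\gamma$ with $|\gamma|/2\le h_\gamma\le C|\gamma|$
such that, for every loop $\gamma$,
\[
 \sum_{\gamma'\text{ meets }\gamma}w_{\gamma'}h_{\gamma'}\le\tfrac52\,h_\gamma .
\]
\end{lemma}

\begin{proof}
Let $\mathsf H_\gamma$ be the event that the exploration visits a vertex
of $\gamma$, time zero included. Let $\mathsf C_\gamma$ be the event that,
from the first such visit, it traverses $\gamma$ exactly once and then
stops. We claim that
\begin{equation}\label{eq:completion}
 \Prb_s(\mathsf C_\gamma)\ge\tfrac65\,w_\gamma\,\Prb_s(\mathsf H_\gamma).
\end{equation}
Condition on the exploration up to its first visit to $\gamma$, at a
vertex $v$. No other vertex of $\gamma$ has been visited, and no edge of
$\gamma$ has been used.

If $v\ne s$, the entering edge is not in $\gamma$, so $\gamma$ visits $v$
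only once. Each of the two traversals of $\gamma$ from $v$ has
probability $3^{-(|\gamma|-t(\gamma))}5^{-t(\gamma)}=w_\gamma$.
The exploration then stops with probability at least $4/5$.
The total is at least $\frac85w_\gamma$.

If $v=s$ and $\gamma$ visits $s$ once, the first step has probability
$1/4$ in place of $1/3$. The total is at least
$2\cdot\frac34\cdot\frac45w_\gamma=\frac65w_\gamma$.

If $v=s$ and $\gamma$ visits $s$ twice, there are four traversals.
The second departure from $s$ has probability $1/10$ in place of $1/5$,
and the final stop is certain. The total is
$4\cdot\frac34\cdot\frac12w_\gamma=\frac32w_\gamma$.
This proves \eqref{eq:completion}.

On $\mathsf C_\gamma$, the closed trail $\gamma$ is the part of the
exploration after its first visit to its terminal vertex.
Completion events for distinct uncoloured loops are therefore disjoint.
Also $\mathsf C_{\gamma'}\subseteq\mathsf H_\gamma$ if $\gamma'$ meets
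$\gamma$. Accounting for the three colours,
\[
 \sum_{\gamma'\text{ meets }\gamma}w_{\gamma'}\Prb_s(\mathsf H_{\gamma'})
 \le3\cdot\tfrac56\,\Prb_s(\mathsf H_\gamma).
\]
Put $h_\gamma=\sum_s\Prb_s(\mathsf H_\gamma)$ and sum over $s$.
The starts on $\gamma$ contribute at least $|\gamma|/2$.
Every step has probability at most $1/3$, so reversing trails and using
Lemma~\ref{lem:trails} gives $\sum_s\Prb_s(\text{visit }v)\le C$ for
each $v$. Hence $h_\gamma\le C|\gamma|$.
\end{proof}

By \eqref{eq:tail} and the bounds on $h$, for $0<\epsilon\le c_0/2$ we have
\[
 \sum_{\gamma'\text{ meets }\gamma}w_{\gamma'}h_{\gamma'}
 (e^{\epsilon|\gamma'|}-1)\le C\epsilon|\gamma|\le2C\epsilon h_\gamma .
\]
We may therefore fix $\epsilon=\epsilon(D,d)\in(0,c_0/2]$ such that
\begin{equation}\label{eq:tilted}
 \sum_{\gamma'\text{ meets }\gamma}w_{\gamma'}h_{\gamma'}e^{\epsilon|\gamma'|}
 \le2.6\,h_\gamma .
\end{equation}

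\subsection{Decay of influence}

Since $J(\gamma,\gamma)=0$, the logarithmic derivative of $Z$ is
\[
 u_\gamma(\lambda):=\frac{\partial\log Z}{\partial\lambda_\gamma}
 =\frac{Z(\lambda J_\gamma)}{Z(\lambda)}\in(0,1].
\]
The occupation probability of $\gamma$ is
$\rho_\gamma(\lambda)=\lambda_\gamma u_\gamma(\lambda)\le\lambda_\gamma$.
For any vector $0\le\chi\le1$, integration along a line segment gives
\begin{equation}\label{eq:interpolation}
 \log\frac{Z(\lambda\chi)}{Z(\lambda)}
 =-\int_0^1\sum_\gamma\lambda_\gamma(1-\chi_\gamma)\,
 u_\gamma\bigl(\lambda(1-s+s\chi)\bigr)\,ds .
\end{equation}

\begin{lemma}[Influence bound]\label{lem:influence}
Let $W\subseteq V$ be nonempty, and put
$\eta_\gamma=2\sqrt{h_\gamma}\,e^{-\epsilon\dist(\gamma,W)/2}$.
If $0\le\lambda,\lambda'\le w$ agree on all loops avoiding $W$, then
$|u_\gamma(\lambda)-u_\gamma(\lambda')|\le\eta_\gamma$ for every $\gamma$.
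Moreover,
\begin{equation}\label{eq:eta-sum}
 \sum_{\gamma\ni v}w_\gamma|\gamma|\,\eta_\gamma\le Ce^{-\epsilon\dist(v,W)/2}
 \qquad(v\in V).
\end{equation}
\end{lemma}

\begin{proof}
Put $\delta_\gamma=1$ if $\gamma$ meets $W$. Otherwise let $\delta_\gamma$
be the supremum of
$(\sqrt{u_\gamma(\lambda)}-\sqrt{u_\gamma(\lambda')})^2$ over all pairs
$\lambda,\lambda'$ as in the statement.

Fix a loop $\gamma$ avoiding $W$. Equation \eqref{eq:interpolation} with
$\chi=J_\gamma$ reads $\sqrt{u_\gamma(\lambda)}=\exp(-\|b\|^2/2)$, where
\[
 b(s,\gamma')=\Bigl(\lambda_{\gamma'}\bigl(1-J(\gamma,\gamma')\bigr)\,
 u_{\gamma'}\bigl(\lambda(1-s+sJ_\gamma)\bigr)\Bigr)^{1/2}.
\]
The norm is that of $L^2$ for Lebesgue measure in $s\in[0,1]$ and
counting measure in $\gamma'$. Define $b'$ from $\lambda'$ in the same
way. The interpolated activities still agree on loops avoiding $W$.
Hence $|b-b'|^2\le w_{\gamma'}\delta_{\gamma'}$ pointwise, and $b=b'=0$
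unless $\gamma'$ meets $\gamma$. The function $e^{-t^2/2}$ has Lipschitz
constant $e^{-1/2}$, so
\begin{equation}\label{eq:contraction}
 \delta_\gamma\le\frac1e\sum_{\gamma'\text{ meets }\gamma}
 w_{\gamma'}\delta_{\gamma'} .
\end{equation}

Let $K=\max_\gamma\delta_\gamma e^{\epsilon\dist(\gamma,W)}/h_\gamma$.
If the maximum is attained at a loop meeting $W$, then $K\le1$.
Otherwise use \eqref{eq:contraction}, \eqref{eq:tilted}, and the
inequality $\dist(\gamma',W)\ge\dist(\gamma,W)-|\gamma'|$ for loops that
meet. They give $K\le2.6K/e$, so $K=0$. In both cases
$\delta_\gamma\le\eta_\gamma^2/4$, which proves the first assertion.
The second follows from \eqref{eq:tail} and
$\dist(\gamma,W)\ge\dist(v,W)-|\gamma|$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:loop-mixing}]
We may assume $W\ne\varnothing$. Let $X_A$ be the set of loops meeting
$A$, and let $\zeta$ be a possible value of it under $\nu_w$, with vertex
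set $V(\zeta)$. Put
$\chi=\one_{\{\gamma\text{ avoids }A\}}\prod_{\gamma'\in\zeta}J_{\gamma'}$.
Then $\nu_\lambda(X_A=\zeta)$ is the weight of $\zeta$ times
$Z(\lambda\chi)/Z(\lambda)$.

Only loops meeting $A\cup V(\zeta)$ contribute to
\eqref{eq:interpolation}. Replacing $\lambda$ by $w$ changes the term of
$\gamma$ by at most $w_\gamma\eta_\gamma$; for loops meeting $W$ this
holds because $\eta_\gamma\ge1$. By \eqref{eq:eta-sum}, the logarithm
changes by at most
\[
 \Theta(\zeta)=C\sum_{v\in A\cup V(\zeta)}e^{-\epsilon\dist(v,W)/2},
\]
where we take $C\ge1$. If $\zeta$ avoids $W$, its weight is the same in
both models, and so
\[
 \nu_\lambda(X_A=\zeta)\ge(1-\Theta(\zeta))\,\nu_w(X_A=\zeta).
\]
If $\zeta$ meets $W$, this holds because $\Theta(\zeta)\ge1$.
The total variation distance is thus at most
\[
 \E_{\nu_w}\Theta(X_A)\le C\sum_{v\in A}e^{-\epsilon\dist(v,W)/2}
 \Bigl(1+\sum_{\gamma\ni v}w_\gamma|\gamma|e^{\epsilon|\gamma|/2}\Bigr).
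\]
Now apply \eqref{eq:tail}.
\end{proof}

\subsection{The Poincar\'e inequality}

\begin{proof}[Proof of Proposition~\ref{prop:loop-poincare}]
\emph{1. A covariance bound.}
Suppose that $\lambda\le tw$ with $0<t\le1$. Discard loops of zero
activity and write $\one_\gamma=\one_{\{\gamma\in X\}}$.
The matrix with entries $\Cov(\one_\gamma,\one_{\gamma'})/\rho_\gamma$
has diagonal entries in $[0,1]$. Its off-diagonal entries are
$\rho_{\gamma'}(\lambda J_\gamma)-\rho_{\gamma'}(\lambda)$.
Apply Lemma~\ref{lem:influence} with $W$ the vertex set of $\gamma$.
These entries have modulus at most $tw_{\gamma'}\eta_{\gamma'}$, so
\[
 \sum_{\gamma'\ne\gamma}
 \frac{|\Cov(\one_\gamma,\one_{\gamma'})|}{\rho_\gamma}\,|\gamma'|
 \le Ct\sum_{v\in V}e^{-\epsilon\dist(v,\gamma)/2}\le C_1t\,|\gamma| .
\]
The last step uses polynomial growth, and $C_1$ depends only on $D,d$.
The spectral radius of the matrix is therefore at most $1+C_1t$, so the
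covariance matrix of the indicators is at most $(1+C_1t)\Diag(\rho)$.
Cauchy--Schwarz, applied to $f$ and
$\sum_\gamma\Cov(f,\one_\gamma)\one_\gamma/\rho_\gamma$, gives
\begin{equation}\label{eq:si}
 \sum_\gamma\frac{\Cov(f,\one_\gamma)^2}{\rho_\gamma}\le(1+C_1t)\Var f .
\end{equation}

\emph{2. Revealing the loops.}
Now let $\lambda\le w$. Give each loop of $X$ an independent uniform time
in $[0,1]$, and let $T_s$ be the set of loops with time at most $s$.
Given the history up to time $s$, the set $X\setminus T_s$ is a loop gas
with activities
\[
 (1-s)\lambda\prod_{\gamma\in T_s}J_\gamma\le(1-s)w .
\]
Let $M_s$ be the conditional expectation of $f(X)$ given that history.
This martingale has finite variation. In terms of the conditional gas,
a loop $\gamma$ is revealed at rate $\rho_\gamma/(1-s)$, and $M_s$ then
jumps by $\Cov(f,\one_\gamma)/\rho_\gamma$.
Hence $v(s)=\E(f(X)-M_s)^2$ satisfies
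\[
 -v'(s)=\frac1{1-s}\,\E\sum_\gamma\frac{\Cov(f,\one_\gamma)^2}{\rho_\gamma}
 \le\Bigl(\frac1{1-s}+C_1\Bigr)v(s),
\]
by \eqref{eq:si}. It follows that $v(s)\ge(1-s)e^{-C_1}\Var f$.
On the other hand, as $s\uparrow1$,
\[
 v(s)\le\E\bigl(f(X)-f(T_s)\bigr)^2
 =(1-s)\,\E\sum_{\gamma\in X}\bigl(f(X)-f(X\setminus\{\gamma\})\bigr)^2+o(1-s).
\]
Divide by $1-s$ and pass to the limit.
\end{proof}

\section{Spin Recovery and Cluster Decay}\label{sec:clusters}

We couple the spins to the loops through a three-colour cluster model.
We then prove that its clusters are small under every spin boundary
condition.

\subsection{Recovering spins from loops}

Write $S_x^a=\alpha_x^a\sigma_x^a$. The \emph{amplitude} $\alpha_x$ is one
of the three cyclic shifts of $(0,p,q)$ or of $(0,q,p)$, according to the
class of $x$, and $\sigma_x\in\{-1,1\}^3$. The sign of the zero
coordinate is an independent fair sign. For $e=xy$ put
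$c_e^a=\alpha_x^a\alpha_y^a$. Then
\begin{equation}\label{eq:es}
 1+S_x\cdot S_y=\Bigl(1-\sum_ac_e^a\Bigr)
 +\sum_{a=1}^32c_e^a\,\one_{\{\sigma_x^a=\sigma_y^a\}},
\end{equation}
and all four terms are nonnegative. Given $S\sim\mu$, give the edges
independent states $\omega_e\in\{0,1,2,3\}$, with probabilities
proportional to these terms. The law of $\omega_e$ depends only on
$S_x,S_y$. An \emph{$a$-cluster} is a connected component of
$(V,\{e:\omega_e=a\})$. Each vertex thus lies in three clusters, and
$\sigma^a$ is constant on $a$-clusters.

Next, independently in each cluster, choose a uniform even subgraph.
At each vertex where it has degree four, choose one of the three
pairings of its edges uniformly. This decomposes the subgraph into
closed trails, which receive the colour of the cluster.
Let $X$ be the set of all these loops.

\begin{lemma}[Spin recovery]\label{lem:recovery}
The set $X$ has law $\nu_w$. Given $X$, the other variables can be
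generated in the following order.
\begin{enumerate}[label=(\roman*)]
\item The amplitudes are independent, and $\alpha_x$ has weight
$\prod_a(\alpha_x^a)^{\deg^a_X(x)}$. Here $\deg_X^a(x)$ counts loop edges
of colour $a$ at $x$, and $0^0=1$.
\item An edge of a loop has that loop's colour as its state.
Each other edge independently has state $a\in\{1,2,3\}$ with probability
$c_e^a$, and state $0$ otherwise.
\item Each cluster receives an independent fair sign.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $k_a$ be the number of $a$-clusters and $m_a$ the number of edges in
state $a$. These edges have $2^{m_a-|V|+k_a}$ even subgraphs.
Let $n_4$ count the vertices with four loop edges of one colour.
Up to a constant, a consistent tuple $(\alpha,\sigma,\omega,X)$ has weight
\[
 3^{-n_4}\,2^{-k_1-k_2-k_3}
 \prod_{e:\,\omega_e=0}\Bigl(1-\sum_ac_e^a\Bigr)
 \prod_{e:\,\omega_e\ne0}c_e^{\omega_e}.
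\]
Summing over signs proves (iii) and removes the power of two.
The four states of an edge outside the loops have total weight one,
which proves (ii). The remaining weight is
$3^{-n_4}\prod_x\prod_a(\alpha_x^a)^{\deg_X^a(x)}$, which proves (i).
By \eqref{eq:moments}, averaging over amplitudes gives $1/3$ at a vertex
visited once. At a vertex visited twice it gives $1/15$ for two
different colours and $\frac13\cdot\frac15$ for equal colours.
These are the weights \eqref{eq:m}.
\end{proof}

We implement the three steps with independent \emph{seeds} $\xi_x$.
The seed $\xi_x$ consists of a uniform variable that selects $\alpha_x$,
three fair signs, and, if $x$ is even, one uniform variable that selects
the state of each incident edge. The sign of an $a$-cluster is the
product of the $a$th signs of its vertices.
Let $\Prb$ be the law of $Y=(X,\xi)$, where $X\sim\nu_w$ is independent
of $\xi$. Then $\alpha,\omega,\sigma$, and $S$ are functions of $Y$, and
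$S\sim\mu$.

For $A\subseteq V$, let $\cF_A$ be generated by the loops meeting $A$ and
the seeds in $A$. Let $\cG_A$ be generated by the loops avoiding $A$ and
the seeds outside $A$. We record three consequences of the construction.
\begin{enumerate}[label=(L\arabic*)]
\item\label{L1} $\cF_A$ determines the amplitudes in $A$ and the states
of edges inside $A$. It also determines any cluster that lies in $A$
together with all its neighbours, and the sign of that cluster.
\item\label{L2} Suppose that $Y,Y'$ differ in one loop, or in one seed,
supported on a vertex set $U$. Their spins agree at each vertex whose
three clusters in $Y$ avoid $U\cup\partial U$. Indeed, only amplitudes
and sign variables in $U$, and edges meeting $U$, can change.
\item\label{L3} Given $(\alpha,\sigma,\omega)$, the law of the variables
generating $\cG_A$ depends only on the following data: the clusters of
vertices outside $A$, with their edges and signs; the states of edges
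meeting $V\setminus A$; and the amplitudes at the ends of these edges.
Indeed, loops and sign variables are conditionally independent between
clusters. Given the loops, each uniform variable is merely conditioned
to produce its own amplitude or edge state.
\end{enumerate}

Let $\cL_r(x)$ be the event that some $y\in B_{r/2}(x)$ shares a cluster
with a vertex at distance at least $r/8$ from $y$. For $r\ge8$, this
event is determined by the edges inside $B_{3r/4}(x)$.

\begin{proposition}[Uniform cluster decay]\label{prop:clusters}
For all $x$, all $r\ge1$, and all values of the spins outside $B_r(x)$,
\[
 \Prb\bigl(\cL_r(x)\mid S_{V\setminus B_r(x)}\bigr)\le Ce^{-cr}.
\]
\end{proposition}

\subsection{Ferromagnetic boundary conditions}

A \emph{cluster boundary condition} for $A\subseteq V$ consists of
amplitudes on $\partial A$ and, for each colour, a partition of
$\partial A$ into blocks. Some blocks are \emph{frozen} and carry a
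prescribed sign. Such a condition defines a law $\Q$ on the amplitudes in
$A$, the signs on $A\cup\partial A$, and the states of edges meeting $A$.
Signs must be constant on blocks and take the prescribed values on
frozen blocks. The weight is the product, over edges meeting $A$, of
the terms of \eqref{eq:es} selected by their states.

Two vertices are \emph{$a$-linked} if they are joined by a chain of edges
in state $a$ and blocks of colour $a$. Write $\Q^+$ for the
\emph{ferromagnetic} law obtained by replacing every prescribed sign
by $+1$.

\begin{lemma}[Cost of frozen signs]\label{lem:cost}
If $M$ vertices belong to a frozen block of some colour, then
$\Q\le20^{4M}\Q^+$ on events determined by $(\alpha,\omega)$.
\end{lemma}

\begin{proof}
Fix $(\alpha,\omega)$. The number of permitted sign assignments for $\Q$
is either zero or the same as for $\Q^+$. The unnormalized weight of
$(\alpha,\omega)$ for $\Q$ is therefore at most its weight for $\Q^+$.
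To compare the normalizing constants, sum over $\omega$ first. Both become
sums of $\prod(1+S_x\cdot S_y)$ over the same free variables.
At most $4M$ factors differ, each by a ratio of at most $20$, by
\eqref{eq:finite-energy}.
\end{proof}

\begin{lemma}[Multi-point bound]\label{lem:multipoint}
Let $z_1,\dots,z_k\in A$ be at distance at least $\ell\ge1$ from each other
and from $\partial A$. For each colour $a$,
\[
 \Q^+(\text{every }z_i\text{ is $a$-linked to a frozen block})
 \le(Ce^{-c\ell})^k .
\]
For $k=2$, the same bound holds for the event that $z_1,z_2$ are
$a$-linked.
\end{lemma}

\begin{proof}
Given $(\alpha,\omega)$, linked classes containing a frozen block have
sign $+1$, and the other classes have independent fair signs.
The conditional expectation of $\prod_iS_{z_i}^a$ is thus nonnegative.
On either event in the statement, each $z_i$ is incident to an edge in
state $a$, so $\alpha_{z_i}^a\ge p$ and the conditional expectation is at
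least $p^k$. It suffices to show that
\begin{equation}\label{eq:multipoint}
 \E_{\Q^+}\prod_iS_{z_i}^a\le\theta^{k/2},\qquad
 \theta=\max_v\sum_{\text{trails }\pi\text{ from }v,\ |\pi|\ge\ell}3^{-|\pi|},
\end{equation}
when $\theta\le1$. Indeed, $\theta\le Ce^{-c_0\ell}$ by
Lemma~\ref{lem:trails}, and for bounded $\ell$ the lemma is trivial.

Let $\E_1$ average over uniform spins in $A$ and independent fair signs on
the unfrozen blocks, with sign $+1$ on frozen blocks. Any product of
boundary signs has $\E_1$-expectation zero or one.
Put $\Phi=\prod_{xy\text{ meets }A}(1+S_x\cdot S_y)$, so that the left side
of \eqref{eq:multipoint} is $\E_1[\Phi\prod_iS^a_{z_i}]/\E_1\Phi$.
Expand $\Phi$, and regard each inserted factor $S^a_{z_i}$ as a source.
At each vertex of $A$ the resulting monomial has degree at most five, so
\eqref{eq:moments} expresses its average as a sum over pairings.
The pairings split the chosen edges into edge-disjoint monochromatic
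trails. Each is closed, or has each of its ends at a source or in
$\partial A$.

Let $\Gamma$ be the family of trails with an end at a source, and
$\Gamma'$ the rest. Write $\chi_\Gamma,\chi_{\Gamma'}$ for the products of
the boundary signs at their ends. Amplitudes are at most one, and
$\mathsf m_{n+n'}\le3^{-n}\mathsf m_{n'}$. A trail in $\Gamma$ uses at least
as many pairs in $A$ as it has edges. The term indexed by
$(\Gamma,\Gamma')$ is therefore at most
\[
 3^{-|\Gamma|}\operatorname{wt}(\Gamma')\,\E_1[\chi_\Gamma\chi_{\Gamma'}].
\]
Here $|\Gamma|$ is the total length, and $\operatorname{wt}(\Gamma')$ is the
product of the vertex weights and boundary amplitudes of $\Gamma'$ alone.
All these quantities are nonnegative. We may thus sum over all source-free
$\Gamma'$, including those that share edges with $\Gamma$. The result is
\[
 3^{-|\Gamma|}\,\E_1[\chi_\Gamma\Phi]\le3^{-|\Gamma|}\,\E_1\Phi .
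\]
Finally, list $\Gamma$ by repeatedly following the trail from the unused
source of least index. Each trail has length at least $\ell$ and uses at
most two sources. Hence $\sum_\Gamma3^{-|\Gamma|}\le\theta^{k/2}$, which
proves \eqref{eq:multipoint}.
\end{proof}

\subsection{Arbitrary boundary conditions}

\begin{lemma}[A first decay estimate]\label{lem:stretched}
There is $L_0(D,d)$ such that, for all integers $L\ge L_0$ and all $x$,
\[
 \Prb\bigl(\cL_L(x)\mid S_{V\setminus B_L(x)}\bigr)\le e^{-\sqrt L}.
\]
\end{lemma}

\begin{proof}
All balls in this proof are centred at $x$. Condition on both the
amplitudes and the signs outside $B_L$; a bound uniform in these data
suffices. Call a vertex \emph{attached} if one of its clusters meets
$V\setminus B_L$. Let $N(r)$ be the expected number of attached vertices
in $B_r$. Put $\ell=\lceil K\log L\rceil$, where $K=K(D,d)$ is a large
constant.

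\emph{1. Conditioning at a sphere.}
Fix an integer $r$ with $\ell\le r\le L$, and let $A=B_{r-1}$.
Reveal the amplitudes outside $A$ and the states of edges not meeting $A$.
For each colour, the revealed edges divide $V\setminus A$ into connected
pieces. Their intersections with $\partial A$ form blocks. Freeze a block
if its piece meets $V\setminus B_L$, with the sign prescribed there.
The conditional law in $A$ is the law $\Q$ of this cluster boundary
condition. A vertex of $A$ is attached exactly when it is linked to a
frozen block. Let $M_r$ be the number of vertices in frozen blocks.
They are attached and lie at distance $r$ from $x$, so
\begin{equation}\label{eq:Mr}
 \E M_r\le N(r)-N(r-1).
\end{equation}

Let $T$ be the number of vertices of $B_{r-\ell}$ linked to a frozen block.
If $T\ge3kD\ell^d$, a greedy choice gives $k$ of them that are linked in
the same colour and lie at mutual distance at least $\ell$.
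By Lemma~\ref{lem:multipoint}, for large $K$ and every $k\ge1$,
\[
 \Q^+(T\ge3kD\ell^d)\le3\bigl(DL^d\cdot Ce^{-c\ell}\bigr)^k\le e^{-k}.
\]
Lemma~\ref{lem:cost} bounds the corresponding $\Q$-probability by
$\min\{1,20^{4M_r}e^{-k}\}$. Summing over $k$ gives
$\E_\Q T\le C\ell^d(M_r+1)$. Since $T=0$ when $M_r=0$, we in fact have
$\E_\Q T\le C_2\ell^dM_r$ for a constant $C_2$. With \eqref{eq:Mr},
\begin{equation}\label{eq:shell}
 N(r-\ell)\le C_2\ell^d\bigl(N(r)-N(r-1)\bigr).
\end{equation}

\emph{2. Iteration over shells.}
Put $b=\lceil2C_2\ell^d\rceil$, and let $s\ge0$ be an integer with
$s+\ell+b\le L$. Sum \eqref{eq:shell} over $s+\ell<r\le s+\ell+b$.
Since $N$ is nondecreasing, this gives
\[
 N(s)\le\tfrac12N(s+\ell+b).
\]
Now let $r=\lfloor3L/4\rfloor$. As $N(L)\le DL^d$ and $\ell+b$ is
polylogarithmic in $L$, for large $L$ we obtain
\[
 N(r)\le DL^d\,2^{-\lfloor L/(4(\ell+b))\rfloor}\le\tfrac12e^{-\sqrt L}.
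\]

\emph{3. The remaining clusters.}
Except with probability $N(r)$, we have $M_r=0$ and hence $\Q=\Q^+$.
On $\cL_L(x)$, two vertices of $B_{5L/8+1}$ at distance $\lceil L/8\rceil$
are linked. For large $L$, both lie at distance at least $L/10$ from
$\partial B_{r-1}$. By Lemma~\ref{lem:multipoint} and a union bound, this
has $\Q^+$-probability at most $CL^{2d}e^{-cL}\le\frac12e^{-\sqrt L}$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:clusters}]
Fix $L\ge\max\{L_0,8\}$ with $D(2L+2)^de^{-\sqrt L}\le1/2$.
We may assume $r\ge100L$. On $\cL_r(x)$, there is a monochromatic path in
$B_{3r/4}(x)$ from some $y_0$ to a vertex at distance at least $r/8$ from
$y_0$. Let $y_{j+1}$ be the vertex following the path's last visit to
$B_{2L+1}(y_j)$. This defines $y_0,\dots,y_n$ for
$n=\lfloor r/(8(2L+2))\rfloor$. Consecutive points are at distance $2L+2$,
and any two are at distance at least $2L+2$. Moreover, $\cL_L(y_j)$ occurs
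for each $j<n$.

For a fixed such sequence, the balls $B_L(y_j)$ are disjoint,
nonadjacent, and contained in $B_r(x)$. Given the spins outside their
union, the spins and edge states inside different balls are independent.
By Lemma~\ref{lem:stretched}, the $n$ events all occur with probability
at most $e^{-n\sqrt L}$. There are at most $Dr^d(D(2L+2)^d)^n$ sequences,
so the required probability is at most $Dr^d2^{-n}$.
\end{proof}

\section{Mixing of the Classical Spins}\label{sec:spins}

\subsection{Weak spatial mixing}

\begin{proof}[Proof of Theorem~\ref{thm:classical}(i)]
Assume $\Lambda\ne V$. Put $r=\dist(\Delta,V\setminus\Lambda)$ and
$s=\lfloor r/10\rfloor$; we may assume $s\ge16$.
Let $\Delta_t$ be the set of vertices within distance $t$ of $\Delta$, and
let $\Prb^\tau=\Prb(\,\cdot\mid S_{V\setminus\Lambda}=\tau)$.
By Proposition~\ref{prop:clusters}, the event
$\mathcal B=\bigcup_{y\in\Delta_{8s}}\cL_s(y)$ has probability at most
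$C|\Delta|e^{-cr}$ under both $\Prb$ and $\Prb^\tau$.

Put $\cF=\cF_{V\setminus\Delta_{4s}}$. Let $\mathcal A$ be the event that
no cluster meets both $V\setminus\Lambda$ and $\Delta_{4s+1}$, and no loop
meets both $V\setminus\Delta_{4s}$ and $\Delta_{3s}$.
Each loop lies in a cluster, so $\mathcal A^c\subseteq\mathcal B$.
By \ref{L1}, $\mathcal A$ belongs to $\cF$, and on $\mathcal A$ the spins
outside $\Lambda$ are determined by $\cF$. Thus, on
$\mathcal A\cap\{S_{V\setminus\Lambda}=\tau\}$,
\[
 \Prb^\tau(\,\cdot\mid\cF)=\Prb(\,\cdot\mid\cF).
\]
On $\mathcal A$, the unrevealed loops form a gas whose activities equal $w$
on loops contained in $\Delta_{3s}$. They include all loops meeting
$\Delta_s$. The seeds in $\Delta_s$ remain independent of the loops and
have their original law. By Proposition~\ref{prop:loop-mixing}, the
conditional law on $\cF_{\Delta_s}$ is within $C|\Delta|e^{-cr}$ of its law
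under $\Prb$.

Let $\widetilde S_\Delta$ be the spins obtained when clusters are formed
using only edges inside $\Delta_s$. This variable is
$\cF_{\Delta_s}$-measurable and equals $S_\Delta$ outside $\mathcal B$.
The total variation distance in question is therefore at most
$2\Prb^\tau(\mathcal B)+\Prb(\mathcal B)+C|\Delta|e^{-cr}$.
\end{proof}

\subsection{Comparing loop moves with spin moves}

In this subsection functions are real, and norms and inner products
without a subscript are those of $L^2(\Prb)$. Define two families of
orthogonal projections,
\[
 \mathsf E_{x,r}=\E[\,\cdot\mid S_{V\setminus B_r(x)}],\qquad
 \mathsf F_{x,r}=\E[\,\cdot\mid\cG_{B_r(x)}].
\]
Their ranges decrease with $r$, and both equal $\E$ once $B_r(x)=V$.
Let $Y^x$ be obtained from $Y$ by resampling $\xi_x$, and let $Y\pm\gamma$
denote the addition or removal of a loop. Put
\[
 \cD_x(f)=\E\sum_{\gamma\in X:\,x\in\gamma}\bigl(f(Y)-f(Y-\gamma)\bigr)^2
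 +\E\bigl(f(Y)-f(Y^x)\bigr)^2,\qquad
 \cD=\sum_{x\in V}\cD_x .
\]
Each $\cD_x^{1/2}$ is a seminorm. Given $\cG_A$, the loops meeting $A$ form
a gas with activities at most $w$, independent of the seeds in $A$.
Proposition~\ref{prop:loop-poincare} and tensorization of variance give
\begin{equation}\label{eq:local-poincare}
 \bigl\|f-\E[f\mid\cG_A]\bigr\|^2\le C\sum_{x\in A}\cD_x(f)
 \qquad(A\subseteq V).
\end{equation}
In particular, $\Var f\le C\cD(f)$. The next two lemmas allow us to
replace $\cD$ by conditional variances of the spins.

\begin{lemma}[Loop moves rarely affect distant spins]\label{lem:moves}
Every $f$ satisfies $\cD_x(f)\le C\|f\|^2$. If $f=\mathsf E_{x,r}f$, then
$\cD_x(f)\le Ce^{-cr}\|f\|^2$.
\end{lemma}

\begin{proof}
Write $I(Y,Y')=\one_{\{f(Y)\ne f(Y')\}}$, and use
$(f(Y)-f(Y'))^2\le2(f(Y)^2+f(Y')^2)I(Y,Y')$.
The pair $(Y,Y^x)$ is exchangeable. Also, adding $\gamma$ to an
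edge-disjoint configuration multiplies its probability by at most
$w_\gamma$. Changing variables in the terms containing $f(Y')^2$ gives
\[
 \cD_x(f)\le\E\Bigl[f(Y)^2\Bigl(
 2\sum_{\gamma\in X:\,x\in\gamma}I(Y,Y-\gamma)
 +2\sum_{\gamma\ni x}w_\gamma I(Y,Y+\gamma)+4I(Y,Y^x)\Bigr)\Bigr],
\]
where the second sum is over loops edge-disjoint from $X$.
At most two loops of $X$ visit $x$. By \eqref{eq:tail}, the expression
multiplying $f(Y)^2$ is at most $C$. This proves the first bound, and also
the second for $r<16$.

Suppose that $f=\mathsf E_{x,r}f$, $r\ge16$, and $\cL_r(x)$ does not occur.
Every loop of $X$ through $x$ then lies in $B_{r/8}(x)$, and every cluster
meeting $B_{r/2}(x)$ lies in $B_r(x)$. By \ref{L2}, the only moves that
can change $f$ are additions of loops longer than $r/4$. Their total
activity is at most $Ce^{-cr}$. Therefore
\[
 \cD_x(f)\le C\,\E\bigl[f^2\bigl(\one_{\cL_r(x)}+e^{-cr}\bigr)\bigr].
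\]
Condition on $S_{V\setminus B_r(x)}$ and apply
Proposition~\ref{prop:clusters}.
\end{proof}

\begin{lemma}[Distant loops carry little extra information]\label{lem:orthogonal}
Let $r\ge1$ and $t\ge8r$ be integers. Suppose that $f_1$ is a function of
$S$ with $\mathsf E_{x,r}f_1=0$, and that $f_2=\mathsf F_{x,t}f_2$. Then
\[
 |\langle f_1,f_2\rangle|\le Ce^{-ct}\|f_1\|\,\|f_2\| .
\]
\end{lemma}

\begin{proof}
All balls are centred at $x$. Let $\mathcal A$ be the event that no cluster
meets both $B_{r+1}$ and $V\setminus B_t$. It is determined by the states
of edges not meeting $B_r$. On $\mathcal A$, all the data listed in
\ref{L3} for $A=B_t$ are determined by those edge states and by the
amplitudes and signs outside $B_r$. Given $S$, the law of these variables
depends only on $S_{V\setminus B_r}$. Hence
$\E[f_2\one_{\mathcal A}\mid S]$ is a function of $S_{V\setminus B_r}$, and
so $\langle f_1,f_2\one_{\mathcal A}\rangle=0$.

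We have $\mathcal A^c\subseteq\cL_t(x)$, and $\cL_t(x)\in\cF_{B_{3t/4}}$.
Given $\cG_{B_t}$, the loops meeting $B_t$ form a gas whose activities
equal $w$ on all loops contained in $B_t$. Apply
Proposition~\ref{prop:loop-mixing} with $A=B_{3t/4}$ and $W=V\setminus B_t$,
and then Proposition~\ref{prop:clusters}. Uniformly in the conditioning,
\[
 \Prb(\mathcal A^c\mid\cG_{B_t})\le\Prb(\cL_t(x))+Ce^{-ct}\le Ce^{-ct}.
\]
Since $f_2$ is $\cG_{B_t}$-measurable,
$\|f_2\one_{\mathcal A^c}\|^2\le Ce^{-ct}\|f_2\|^2$.
Cauchy--Schwarz finishes the proof.
\end{proof}

\subsection{The block Poincar\'e inequality}

\begin{proof}[Proof of Theorem~\ref{thm:classical}(ii)]
It suffices to treat a real function $f$ of $S$. For integers $r\ge1$,
define vectors indexed by $V$:
\[
 a_r(x)=\|f-\mathsf E_{x,r}f\|,\qquad b_r(x)=\|f-\mathsf F_{x,r}f\| .
\]
By \eqref{eq:local-poincare} and polynomial growth,
\begin{equation}\label{eq:b}
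 \|b_r\|_{\ell^2(V)}\le Cr^{d/2}\,\cD(f)^{1/2}.
\end{equation}

\emph{1. Large spin blocks have polynomial cost.}
Let $f_1=f-\mathsf E_{x,r}f$ and $t_j=2^{j+3}r$. Decompose $f$ as the
finite sum
\[
 f=\E f+(f-\mathsf F_{x,t_0}f)
 +\sum_{j\ge0}(\mathsf F_{x,t_j}f-\mathsf F_{x,t_{j+1}}f).
\]
The $j$th summand is fixed by $\mathsf F_{x,t_j}$ and has norm at most
$b_{t_{j+1}}(x)$. Take the inner product with $f_1$, and note that
$\langle f_1,f\rangle=\|f_1\|^2$ and $\E f_1=0$.
Lemma~\ref{lem:orthogonal} gives
\[
 a_r(x)\le b_{t_0}(x)+C\sum_{j\ge0}e^{-ct_j}b_{t_{j+1}}(x).
\]
Minkowski's inequality and \eqref{eq:b} yield
\begin{equation}\label{eq:a}
 \|a_r\|_{\ell^2(V)}\le Cr^{d/2}\,\cD(f)^{1/2}.
\end{equation}

\emph{2. Large spin blocks have exponentially small weight.}
Let $R\ge1$ be an integer and $r_j=2^jR$. Now decompose
\[
 f=\E f+(f-\mathsf E_{x,R}f)
 +\sum_{j\ge0}(\mathsf E_{x,r_j}f-\mathsf E_{x,r_{j+1}}f).
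\]
Applying Lemma~\ref{lem:moves} to each term gives
\[
 \cD_x(f)^{1/2}\le Ca_R(x)+C\sum_{j\ge0}e^{-cr_j}a_{r_{j+1}}(x).
\]
Take $\ell^2(V)$ norms and use \eqref{eq:a}:
\[
 \cD(f)^{1/2}\le C\|a_R\|_{\ell^2(V)}
 +\Bigl(C\sum_{j\ge0}e^{-c2^jR}(2^{j+1}R)^{d/2}\Bigr)\cD(f)^{1/2}.
\]
The constants do not depend on $R$. Choose $R=R(D,d)$ so that the
expression in parentheses is at most $1/2$. Since $\cD(f)$ is finite,
we conclude that
\[
 \Var_\mu f\le C\cD(f)\le C\sum_{x\in V}a_R(x)^2 . \qedhere
\]
\end{proof}

\section{The Quantum Model}\label{sec:quantum}

\subsection{The spectral gap}

\begin{proof}[Proof of Theorem~\ref{thm:gap}]
Let $\psi\perp\Psi$, and put $f(S)=\psi(S)/\Psi(S)$.
By \eqref{eq:isometry}, $\E_\mu f=\langle\Psi,\psi\rangle=0$ and
$\Var_\mu f=\|\psi\|^2$.

Take $R$ from Theorem~\ref{thm:classical}, and let $B=B_R(x)$.
The operator $H_B$ acts on a bounded number of spins, each of size at
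most two. Up to relabelling and tensoring with the identity, only
finitely many such operators occur. Their positive eigenvalues are
therefore at least some $g_R=g_R(D,d)>0$.

Let $\phi=\Pi_B\psi$. By \eqref{eq:kernel}, the ratio $\phi(S)/\Psi(S)$
depends only on $S_{V\setminus B}$. Conditional expectation is the best
approximation by such functions, so
\[
 \E_\mu\bigl|f-\E_\mu[f\mid S_{V\setminus B}]\bigr|^2
 \le\E_\mu\Bigl|\frac{\psi-\phi}\Psi\Bigr|^2
 =\|\psi-\phi\|^2\le\frac{\langle\psi,H_B\psi\rangle}{g_R}.
\]
Each edge meets at most $2DR^d$ of the balls $B_R(x)$.
Summing over $x$ and applying Theorem~\ref{thm:classical}(ii) gives
\[
 \|\psi\|^2\le\frac{2CDR^d}{g_R}\,\langle\psi,H\psi\rangle . \qedhere
\]
\end{proof}

\subsection{Local indistinguishability}

\begin{proof}[Proof of Theorem~\ref{thm:ltqo}]
Put $r=\dist(\Delta,V\setminus\Lambda)$; we may assume $r\ge2$.
Evaluate the variables on $\partial\Delta$ in $\Psi_\Delta$ at
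$S_{\partial\Delta}$. This gives a nonzero vector in the Hilbert space of
$\Delta$. Let $\widehat O(S_{\partial\Delta})$ be the expectation of $O$ in
the normalized vector, so that $|\widehat O|\le\|O\|$.

Let $\psi\in\ker H_\Lambda$ be a unit vector, and let $\mu_\psi$ be the
spin law with density $|\psi(S)|^2$ relative to the uniform law.
By \eqref{eq:kernel}, evaluating the variables of $\psi$ outside $\Delta$
gives a scalar multiple of the vector just defined. Applying
\eqref{eq:isometry} to those variables yields
\[
 \langle\psi,O\psi\rangle=\E_{\mu_\psi}\widehat O(S_{\partial\Delta}).
\]
Again by \eqref{eq:kernel}, $\mu_\psi$ is a mixture of the laws
$\mu(\,\cdot\mid S_{V\setminus\Lambda})$, and $\mu_\Psi=\mu$.
Theorem~\ref{thm:classical}(i), applied to $\partial\Delta$, gives
\[
 |\langle\psi,O\psi\rangle-\langle\Psi,O\Psi\rangle|\le C|\Delta|e^{-cr}\|O\| .
\]
The norm of an operator is at most twice its numerical radius, so the
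theorem follows.
\end{proof}

\subsection{The thermodynamic limit}

\begin{proof}[Proof of Corollary~\ref{cor:infinite}]
Fix a vertex $o$, and let $G_n$ be the subgraph induced on $B_n(o)$.
It is admissible with the same constants, and its spin sizes agree with
those of $G$ on $B_{n-1}(o)$. Let $\Psi^{(n)}$ be its ground state and
$\varrho_n$ the associated expectation. Each local observable of $G$ is an
observable of $G_n$ for large $n$. Any subsequential limit of $\varrho_n$
has zero energy, which proves existence.

Let $\varrho$ be any zero-energy state, and put $\Lambda=B_{n-2}(o)$.
The restriction of $\varrho$ to $B_{n-1}(o)$ is a mixture of vectors
annihilated by $H_\Lambda$. Tensor them with a fixed unit vector on the
remaining vertices of $G_n$. Theorem~\ref{thm:ltqo} then shows that
$\varrho_n(O)\to\varrho(O)$ for every local $O$. This proves uniqueness.

For \eqref{eq:clustering}, assume $\dist(\Delta,\Delta')\ge2$, and let
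$\Lambda$ consist of the vertices of $G_n$ at distance at least two from
$\Delta'$. Both $\Psi^{(n)}$ and $O'\Psi^{(n)}$ lie in $\ker H_\Lambda$.
Take the matrix element between them in Theorem~\ref{thm:ltqo}, and let
$n\to\infty$.

Finally, for large $n$, the energy of $O\Psi^{(n)}$ in $G_n$ equals
$\varrho_n(O^*[H,O])$. Its component orthogonal to $\Psi^{(n)}$ has squared
norm $\varrho_n(O^*O)-|\varrho_n(O)|^2$. Theorem~\ref{thm:gap} gives
\eqref{eq:gns} in the limit.
\end{proof}

\section{Discussion and open problems}\label{sec:discussion}

The three main hypotheses play separate roles. The degree bound makes the
exploration substochastic and gives the constant $5/2$. Bipartiteness
makes the loop weights nonnegative. Polynomial growth makes trails
subcritical and lets exponential decay dominate all volume factors.
The following questions are not answered by this proof.

\paragraph{Lattices with odd cycles.}
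Does Theorem~\ref{thm:gap} hold for every graph of polynomial growth and
maximum degree four? This would complete the AKLT conjecture in the form
stated in the introduction. Loops of odd length have negative activity,
so neither the contraction in Lemma~\ref{lem:influence} nor the positive
expansion in Lemma~\ref{lem:multipoint} applies.

\paragraph{Open boundaries and stability.}
On a finite piece of a lattice, Theorem~\ref{thm:gap} assigns each boundary
vertex the spin determined by its degree in that piece. Keeping the bulk
spin instead gives a degenerate ground space. Is the gap above this space
bounded below on boxes of the diamond lattice? Such local gap estimates,
together with local indistinguishability, are the main inputs to the
stability theory used in \cite{JNY26}.

\paragraph{The size of the gap.}
Our constant $g_*$ involves the smallest positive eigenvalue of a
Hamiltonian on a large ball, and we have made no attempt to estimate it.
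A useful numerical bound for the diamond lattice would require a
quantitative version of Sections~\ref{sec:clusters} and~\ref{sec:spins}.

\paragraph{Disclosure of AI use.}
This manuscript, including its proofs, was written by an AI system.

\end{document}
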